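# Optimal regularity of optimal convex shapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar convex set of given area minimizing the $k$-th Dirichlet eigenvalue is $C^{1,1/2}$, and that its boundary consists of finitely many segments and analytic arcs. This settles the planar case of a conjecture on the regularity of optimal convex shapes. The result extends to general spectral functionals and to linear-quadratic PDE-constrained problems with analytic data. It is false for $C^\infty$ data. Without analyticity we prove, in every dimension, that the normal has modulus of continuity $1/|\log r|$, and we show that this modulus is optimal.

## 1. Introduction

We consider two problems over bounded open convex sets $\Omega\subset\mathbb R^d$.

**(S)** Minimize $F(\lambda_1(\Omega),\dots,\lambda_k(\Omega))$ subject to $|\Omega|=1$. Here $\lambda_i$ are the Dirichlet eigenvalues, $F$ is $C^1$, $\partial_iF\ge0$ and $\nabla F\neq0$. The main example is $F=\lambda_k$.

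**(P)** Minimize $\int_\Omega j(x,u)\,dx$, where $u\in H^1_0(\Omega)$ solves $-\Delta u=f$. Here $f$ is locally bounded, $j$ is locally Lipschitz, and $j(x,0)>0$.

Throughout, a minimizer need only be local with respect to the Hausdorff distance.

### Previous results

Bartels and Wachsmuth [BW] studied the approximation of problems of type (P) and observed corners numerically when $j(x,0)=0$. With a volume term or volume constraint, Bucur [B1] proved $C^1$ regularity. To our knowledge this is the best unconditional result. Minimizers are $C^{1,1}$ when a perimeter term is added [LNP, LP], but that regularity comes from the perimeter.

For $\lambda_2$ in the plane, Henrot and Oudet [HO] showed that the stadium is not optimal. Lamboley [L] proved that the minimizer is $C^{1,1/2}$, and no better, *assuming* that its boundary contains only finitely many segments. He noted that the proof of finiteness in [HO] is incomplete, and that even the existence of one strictly convex arc was unknown. Lamboley and Prunier [LP, Introduction] state the sharp regularity for $\lambda_k$ as an open problem, with expected answer $C^{1,1/2}$.

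### New results

**Theorem A.** *Let $d=2$. Let $\Omega$ minimize (S), or minimize (P) with*
$$j(x,u)=a(x)+j_1(x)u+j_2u^2,\qquad j_2\in\mathbb R,\tag{1.1}$$
*where $f,a,j_1$ are real-analytic near $\overline\Omega$. Then $\partial\Omega$ is $C^{1,1/2}$. It consists of finitely many segments (possibly none) and finitely many strictly convex arcs, which are real-analytic away from their endpoints.*

No assumption is made on multiplicities. Theorem A verifies the hypothesis of [L, Theorem 1.1]. Hence planar minimizers of $\lambda_2$ are not $C^{1,\alpha}$ for any $\alpha>1/2$, and the exponent is sharp.

**Theorem B.** *Let $d\ge2$ and let $\Omega$ minimize (S) or (P). Then its outer normal $\nu$ satisfies*
$$\sup_{x\in\partial\Omega}\int_0^1\operatorname*{osc}_{\partial\Omega\cap B_r(x)}\nu\ \frac{dr}r<\infty .$$
*In particular, $|\nu(x)-\nu(y)|\le C/|\log|x-y||$ for $|x-y|\le\frac12$.*

**Theorem C.** *Let $\omega$ be a modulus of continuity with $\omega(r)|\log r|\to0$ as $r\to0$. There are $f,a\in C^\infty(\mathbb R^2)$, $a>0$, such that (P) with $j=a-fu$ has a unique global minimizer, and its boundary is not $C^{1,\omega}$.*

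So with smooth data a minimizer need not be $C^{1,\alpha}$ for any $\alpha>0$. We do not decide whether minimizers of (S) are $C^{1,\alpha}$ when $d\ge3$.

The main step is the finiteness of the number of segments. Optimality forces a quadratic expression in the normal derivatives to have a local minimum inside every segment. A boundary integral formula shows that such minima can accumulate only where all negative moments of the curvature are finite. A majorant argument bounds these moments exponentially, so the curvature vanishes near the accumulation point, a contradiction. Positivity enters as in Pringsheim's theorem. The conclusion resembles the finite-gap theorem for equilibrium measures in analytic fields [DKM].

We write $\sigma_u=-\partial_\nu u$ and extend functions in $H^1_0(\Omega)$ by zero. On convex domains, Dirichlet solutions with $L^2$ data lie in $H^2$ [G].

## 2. Proof of Theorem B

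Let $w\in H_0^1(\Omega)$ solve $-\Delta w=1$, and put $\mathcal T(\Omega)=\int w$. The function $w$ is Lipschitz and has convex superlevel sets [K].

**Step 1.** For convex $\Omega'\subset\Omega$ close to $\Omega$,
$$|\Omega\setminus\Omega'|\le C\big(\mathcal T(\Omega)-\mathcal T(\Omega')\big).\tag{2.1}$$
For (P), this follows from minimality, $j(x,0)>0$ and the maximum principle bound $|u_\Omega-u_{\Omega'}|\le C(w_\Omega-w_{\Omega'})$. For (S), compare $\Omega$ with the dilate of $\Omega'$ of volume one, and use the estimate $\lambda_i(\Omega')-\lambda_i(\Omega)\le C(\mathcal T(\Omega)-\mathcal T(\Omega'))$ of [B2].

**Step 2.** We adapt the nondegeneracy argument of [AC]. Fix a direction, and let $C_\delta$ be the cap of $\Omega$ of height $\delta$ in that direction. Convexity gives $|C_{2\delta}|\le2^d|C_\delta|$. Choose $0\le\eta\le1$ with $\eta=1$ on $C_\delta$, $\eta=0$ on $\Omega\setminus C_{2\delta}$ and $|\nabla\eta|\le1/\delta$. Put $\Omega'=\Omega\setminus\overline{C_\delta}$ and $M=\sup_{C_{2\delta}}w$. Since $w_{\Omega'}$ is the projection of $w$ onto $H^1_0(\Omega')$,
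$$\mathcal T(\Omega)-\mathcal T(\Omega')\le\int|\nabla(\eta w)|^2=\int\big(\eta^2w+w^2|\nabla\eta|^2\big)\le\Big(M+\frac{M^2}{\delta^2}\Big)|C_{2\delta}|.$$
By (2.1), $M\ge c\delta$ for small $\delta$, uniformly in the direction. Comparing support functions, every $x\in\partial\Omega$ lies within $2\delta$ of the convex set $\{w\ge c\delta\}$. As $w$ is Lipschitz, its mean over $B_r(x)$ is at least $cr$ for small $r$.

Since $\Delta w\le\sigma_w\,dS$ in $\mathbb R^d$, this mean is at most $C\int_0^rs^{1-d}\int_{B_s(x)\cap\partial\Omega}\sigma_w\,dS\,ds$. Lebesgue differentiation gives
$$\sigma_w\ge c>0\quad\text{a.e. on }\partial\Omega.\tag{2.2}$$

**Step 3.** Let $H$ be a supporting half-space at $x\in\partial\Omega$, with inner normal $n$ and Green function $G_H$. For $z=x+\varepsilon n$,
$$0\le w(z)=\int_\Omega G_H(z,y)\,dy-\int_{\partial\Omega}G_H(z,y)\sigma_w(y)\,dS(y).$$
The first integral is at most $C\varepsilon$. Divide by $\varepsilon$ and use (2.2) and Fatou's lemma to get
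$$\int_{\partial\Omega}\frac{n\cdot(y-x)}{|y-x|^d}\,dS(y)\le C,\quad\text{uniformly in }x.\tag{2.3}$$
Cover $\partial\Omega$ by finitely many graphs of convex Lipschitz functions $\psi$. Let $x=(x',\psi(x'))$, and let $\partial H$ be the graph of $\ell$. The nonnegative convex function $\psi-\ell$ satisfies
$$\sup_{B_r(x')}|\nabla(\psi-\ell)|\le Cr^{-d}\int_{B_{4r}(x')}(\psi-\ell).$$
Integrating against $dr/r$ and using (2.3) proves the first assertion. The second follows because the oscillation is monotone in $r$. ∎

## 3. The optimality condition in the plane

In this section $d=2$, and $\Omega$ minimizes (S), or (P) with $j$ as in (1.1) and data that need only be smooth.

Assume $0\in\Omega$ and write $\Omega=\{r<1/\gamma(\theta)\}$. We call $\gamma$ the gauge, and convexity means $\gamma''+\gamma\ge0$. We parametrize $\partial\Omega$ by $\theta$ and put $K=\operatorname{supp}(\gamma''+\gamma)$. From now on, a *segment* is a component of $\partial\Omega\setminus K$. Since $\partial\Omega$ is $C^1$, the set $K$ has no isolated points.

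**Lemma 3.1.** *There are a bounded $U\in H^1_0(\Omega;\mathbb R^q)$, a constant matrix $A$, a symmetric bilinear form $\langle\cdot,\cdot\rangle$ on $\mathbb R^q$, and smooth functions $\mathbf f$ and $a>0$, such that $-\Delta U=AU+\mathbf f$ and the function*
$$g=\langle\sigma,\sigma\rangle-a,\qquad\sigma=\sigma_U,$$
*is bounded and satisfies*
$$\int g\gamma^{-3}(\gamma_1-\gamma)\,d\theta\ge0\quad\text{for every convex gauge }\gamma_1.\tag{3.1}$$
*Under the hypotheses of Theorem A, $\mathbf f$ and $a$ are analytic.*

*Proof.* Put $\eta=\gamma_1-\gamma$. The convex set with gauge $\gamma+t\eta$ is the image of $\Omega$ under the bi-Lipschitz map $x\mapsto x/(1+t\eta/\gamma)$. Its initial velocity $V$ satisfies $V\cdot\nu\,dS=-\eta\gamma^{-3}d\theta$. Hadamard's formulas apply because the states are in $H^2$ [HP, Chapter 5].

For (P), let $p\in H^1_0(\Omega)$ solve $-\Delta p=j_1+2j_2u$. The derivative of the functional is $\int(a+\sigma_u\sigma_p)V\cdot\nu\,dS$. Take $U=(u,p)$ and $\langle\sigma,\sigma\rangle=-\sigma_u\sigma_p$.

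For (S), $\Omega$ minimizes $F(|\Omega|\lambda_1,\dots,|\Omega|\lambda_k)$ without area constraint. The right derivative of $\lambda_i$ is at most the maximum of $-\int\sigma_u^2\,V\cdot\nu\,dS$ over normalized $\lambda_i$-eigenfunctions $u$. Put $a=\sum\lambda_i\partial_iF>0$. Let $\mathcal G$ be the convex hull of the functions $\sum_i\partial_iF\,\sigma_{u_i}^2$, where $u_i$ ranges over normalized $\lambda_i$-eigenfunctions. This set is compact and finite-dimensional, and
$$\max_{G\in\mathcal G}\int(a-G)V\cdot\nu\,dS\ge0\quad\text{for each }\gamma_1.$$
By the minimax theorem, one $G$ works for all $\gamma_1$. It equals $|\sigma_U|^2$ for a vector $U$ of eigenfunctions. Take $A$ diagonal and $\mathbf f=0$.

In both cases $|U|\le Cw$, so $g$ is bounded. ∎

The following multiplier is due to Lamboley and Novruzi [LN].

**Lemma 3.2.** *Condition (3.1) holds if and only if there is a periodic $\xi\in W^{2,\infty}$ with*
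$$\xi''+\xi=g\gamma^{-3},\qquad\xi\ge0,\qquad\xi=\xi'=0\ \text{ on }K.\tag{3.2}$$
*In that case $g$ has a local minimum inside every segment.*

*Proof.* Put $\rho=g\gamma^{-3}$. By (3.1), $\int\rho\gamma=0$, and $\int\rho\eta\ge0$ whenever $\eta''+\eta\ge0$. In particular $\rho$ is orthogonal to $\cos$ and $\sin$, so $\xi''+\xi=\rho$ has a periodic solution. It satisfies $\int\xi\,dm\ge0$ for every measure $m\ge0$ with $\int e^{i\theta}dm=0$. By separation in $\mathbb R^3$, adding a combination of $\cos$ and $\sin$ makes $\xi\ge0$. Then $\int\xi\,d(\gamma''+\gamma)=0$ gives (3.2). The converse follows by integration by parts.

On a segment whose line has distance $d_0$ from the origin, put $\zeta=\xi/(d_0^2\gamma)$. In arclength, (3.2) becomes
$$\zeta''=g,\qquad\zeta\ge0,\qquad\zeta=\zeta'=0\text{ at both ends}.\tag{3.3}$$
Either $g\equiv0$, or $\zeta'$ is positive at one point and negative at a later one. In the second case $g$, which is smooth on the segment, takes the signs $+,-,+$ in this order. ∎

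As in [L], we use a conformal map $\varphi:\mathbb D\to\Omega$ with $\varphi(0)=0$ and $\varphi'(0)=R>0$. Let $\kappa\ge0$ be the curvature measure of $\partial\Omega$, pulled back to $\partial\mathbb D$. The Schwarz–Christoffel formula for convex domains [P] gives
$$\log|\varphi'(z)|=W(z):=\log R+\frac1\pi\int\log\frac1{|z-z'|}\,d\kappa(z').\tag{3.4}$$
The function $W$ is lower semicontinuous and bounded below on $\overline{\mathbb D}$.

**Lemma 3.3.** *The function $\log\varphi'$ is continuous on $\overline{\mathbb D}$, $U\in C^1(\overline\Omega)$, and $g=0$ on $K$. Moreover $\hat\sigma=-\partial_r(U\circ\varphi)$ lies in $C^\alpha(\partial\mathbb D)$ for all $\alpha<1$, and*
$$W=\tfrac12\log\frac{\langle\hat\sigma,\hat\sigma\rangle}{a\circ\varphi}\quad\text{on }\operatorname{supp}\kappa.\tag{3.5}$$

*Proof.* Since $\kappa$ has no atoms, $|\varphi'(z)|\le C_\varepsilon(1-|z|)^{-\varepsilon}$ for every $\varepsilon>0$. Hence the Laplacians of $U\circ\varphi$ and $w\circ\varphi$ lie in every $L^p$, $p<\infty$, and both functions are in $C^{1,\alpha}(\overline{\mathbb D})$. Conformal invariance of Green's formula gives $\sigma\circ\varphi=\hat\sigma e^{-W}$ a.e., and likewise for $w$. By (2.2), $W\le C$ a.e. on the circle, hence everywhere on it by lower semicontinuity. So $\varphi$ is bi-Lipschitz on the circle.

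Define $\sigma$, and thus $g$, at every point by $\sigma\circ\varphi=\hat\sigma e^{-W}$. Dominated convergence in (3.4) shows that every point of the circle is a Lebesgue point of $W$, and therefore of $g$. At $\theta_0\in K$, (3.2) now gives
$$\xi(\theta)=\big(\tfrac12g(\theta_0)\gamma(\theta_0)^{-3}+o(1)\big)(\theta-\theta_0)^2.$$
Since $\theta_0$ is not isolated in $K$, we get $g(\theta_0)=0$. This proves (3.5).

A logarithmic potential that is continuous on the support of its measure is continuous everywhere [R, §3.1]. Thus $W$ is continuous. So is $\arg\varphi'$, because $\partial\Omega$ is $C^1$. It follows that $U\in C^1(\overline\Omega)$. ∎

## 4. There are finitely many segments

We now assume that $a$ and $\mathbf f$ are analytic.

### 4.1 A boundary integral formula

**Lemma 4.1.** *For every $X\in\partial\Omega$, with inner normal $n$ and $D=(X-Y)\cdot(X-Y)$,*
$$\sigma(X)=-\int_{\partial\Omega}n\cdot(Y-X)\Big[\frac{S_0(X,Y)}D+S_1(X,Y)\log D\Big]dS(Y).\tag{4.1}$$
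*The vector functions $S_0,S_1$ are bounded, continuous, and holomorphic in $X$ in a fixed neighbourhood of $\overline\Omega$ in $\mathbb C^2$. Moreover $S_0(Y,Y)=\sigma(Y)/\pi$.*

*Proof.* The Bessel series, with $A$ in place of the spectral parameter, gives a radial fundamental matrix $\Gamma$ of $-\Delta-A$. It satisfies
$$\nabla\Gamma(X-Y)=\frac{Y-X}{2\pi}\,\Xi(D),\qquad\Xi(D)=D^{-1}\mathrm{Id}+J_1(D)\log D+J_2(D),$$
with $J_1,J_2$ entire. We have $U=\Gamma*(\mathbf f1_\Omega-\sigma\,dS)$ in $\mathbb R^2$.

Add the values of $\partial_nU$ at $X+\varepsilon n$ and $X-\varepsilon n$. The sum tends to $\sigma(X)$. If $Y-X=(t,h)$ in tangential and normal coordinates, the singular parts of the two kernels satisfy
$$\Big|\frac{h-\varepsilon}{t^2+(h-\varepsilon)^2}+\frac{h+\varepsilon}{t^2+(h+\varepsilon)^2}\Big|\le\frac{2h}{t^2}.$$
The right side is integrable on $\partial\Omega$ near $X$ by (2.3). Dominated convergence gives
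$$\sigma(X)=\frac1\pi\int n\cdot(Y-X)\,\Xi(D)\,(\mathbf f1_\Omega\,dY-\sigma\,dS).$$
Integrating along rays from $X$ turns the volume term into
$$\frac1\pi\int_{\partial\Omega}\big[n\cdot(Y-X)\big]\big[\nu(Y)\cdot(Y-X)\big]\int_0^1\tau^2\,\Xi(\tau^2D)\,\mathbf f(X+\tau(Y-X))\,d\tau\,dS(Y).$$
This has the required form, and its contribution to $S_0$ vanishes at $X=Y$. ∎

### 4.2 Local kernel estimates

Suppose that there are infinitely many segments, and choose a local minimum of $g$ in each. A subsequence of these points converges to a point of $K$. Move that point to the origin, and write the boundary nearby as the graph of a convex $C^1$ function $\psi$ on $[-\delta,\delta]$, with $\psi(0)=\psi'(0)=0$. The small number $\delta$ is fixed, with size specified in §4.4.

Put $\mu=\psi''$ and $\sigma_0=\sigma(0)$. Then
$$0\in\operatorname{supp}\mu,\qquad\langle\sigma_0,\sigma_0\rangle=a(0)>0,\qquad\int|\log|s||\,d\mu(s)<\infty,$$
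the last by (2.3). Let $x_i\to0$ be the abscissas of the minima. They lie outside $\operatorname{supp}\mu$.

For $x=0$ or $x=x_i$, put $\ell_x(z)=\psi(x)+\psi'(x)(z-x)$, $r=|x|$ and $m=|\psi'(x)|$. Insert $X=(z,\ell_x(z))$ in (4.1). For $z=x=0$, and for real $z$ near $x=x_i$, we get
$$\sigma(z)=B_x(z)-\int_{-\delta}^\delta(\psi-\ell_x)(t)\,k_x(z,t)\,dt=B_x(z)-\int H_x(z,s)\,d\mu(s).\tag{4.2}$$
Here $B_x$ is the contribution of the rest of the boundary. It is holomorphic in a fixed disc about $0$, where $|B_x-B_0|\le Cm$. With $Y=(t,\psi(t))$, the kernels are
$$k_x(z,t)=\sqrt{\frac{1+\psi'(t)^2}{1+m^2}}\Big[\frac{S_0}D+S_1\log D\Big],\qquad H_x(z,s)=\int_s^{\pm\delta}(t-s)\,k_x(z,t)\,dt,$$
where $\pm$ is the sign of $s-x$.

Write $\epsilon(x,t)$ for any bounded quantity that tends to $0$ as $(x,t)\to0$, uniformly in $z$. For complex $z$ with $|z-x|\le\frac34|t-x|$, we have $D=(t-z)^2\big(1+O(m^2+\psi'(t)^2)\big)$. So $k_x$ is holomorphic there and
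$$k_x(z,t)=\frac{\sigma_0/\pi+\epsilon(x,t)}{(t-z)^2}.$$
Apply Cauchy's estimate and the identity $\int_s^{\pm\infty}2(t-s)(t-z)^{-3}dt=(s-z)^{-1}$. For $|z-x|\le\frac12|s-x|$ this gives
$$|H_x(z,s)|\le C|\log|s-x||,\qquad\partial_zH_x(z,s)=\frac{\sigma_0/\pi+\epsilon(x,s)}{s-z}.\tag{4.3}$$
If $|t|\ge10r$ and $|z|\le|t|/2$, then $|\ell_x(z)|\le Cm|t|$, so $|k_x-k_0|\le Cm/t^2$. Hence, for $|s|\ge10r$ and at $z=x$,
$$|H_x-H_0|\le Cm|\log|s||,\qquad|\partial_z^l(H_x-H_0)|\le Cm|s|^{-l}\quad(l=1,2).\tag{4.4}$$

### 4.3 All negative moments of the curvature are finite

Put $M_N=\int|s|^{-N}d\mu$. Let $\Pi_N$ denote the Taylor polynomial of degree $N$ at $z=0$. If $M_N<\infty$, then (4.3) allows us to define
$$T(z)=\sum_{n=0}^Nc_nz^n=\Pi_NB_0(z)-\int\Pi_NH_0(z,s)\,d\mu(s),\qquad b(z)=\langle T(z),T(z)\rangle-a(z,0).$$
The coefficients $c_n$ do not depend on $N$, and $c_0=\sigma_0$.

**Lemma 4.2.** *If $N\ge0$ is even and $M_N<\infty$, then $b'(z)=O(z^N)$ and $M_{N+2}<\infty$.*

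*Proof.* Let $x=x_i\to0$. Constants may depend on $N$. Define
$$I=\int\Big(\frac xs\Big)^N\frac{d\mu(s)}{(s-x)^2},\qquad L=\int\Big(\frac xs\Big)^N\frac{d\mu(s)}{|s-x|}.$$
Then $L\ge cr^N$. Integrating only between $0$ and $x$ gives $m\le rL$ and $m\le r^2I$. For every $\eta>0$ and large $i$,
$$L\le\eta\sqrt{r^NI}+C_\eta r^N.\tag{4.5}$$
To see this, apply Cauchy–Schwarz on a neighbourhood of $0$ on which $\int|s|^{-N}d\mu\le\eta^2$, and estimate the rest directly.

Write $\mathcal E$ for any quantity that, for every $\eta>0$ and large $i$, is bounded by $\eta I+C_\eta r^N$. Thus $L$, $L^2$ and $m/r$ are of type $\mathcal E$.

Put $e=\sigma-T$ and $\mathcal D=\partial_z-N/z$. We claim that at $z=x$,
$$|e'|\le CL,\qquad\mathcal De'=-\frac{\sigma_0}\pi I+\mathcal E,\tag{4.6}$$
$$|e|\le C\big(rL+r^2|\log r|\,I\big)\quad\text{if }N\ge2.\tag{4.7}$$

By (4.2), $e=(B_x-\Pi_NB_0)-\int(H_x-\Pi_NH_0)\,d\mu$. Since $\mathcal Dz^N=0$, the first term contributes $O(m+r^{N+1})$ to $e$, $O(m+r^N)$ to $e'$, and $O(m/r+r^N)$ to $\mathcal De'$. These are admissible errors.

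For the integral, define $E$ by
$$\partial_z(H_x-\Pi_NH_0)=\frac{\sigma_0}\pi\,\frac{(z/s)^N}{s-z}+E(z,s).$$
The fraction $(z/s)^N/(s-z)$ is the Taylor remainder of $1/(s-z)$, and
$$\mathcal D\,\frac{(z/s)^N}{s-z}=\frac{(z/s)^N}{(s-z)^2}.$$
This produces the main term in (4.6). We estimate the rest in two regions.

*The region $|s|\le10r$.* Apply (4.3) and Cauchy's estimates both at $x$ and at $0$. At $z=x$ they give
$$|E|=o(1)\Big(\frac1{|s-x|}+\frac{r^{N-1}}{|s|^N}\Big),\qquad|\partial_zE|=o(1)\Big(\frac1{|s-x|^2}+\frac{r^{N-2}}{|s|^N}\Big).$$
Since $|s-x|\le11r$, these contribute $o(L)$ to $e'$ and $o(I)$ to $\mathcal De'$. For $N\ge2$ we also have
$$|H_x|+|\Pi_NH_0|\le C\Big(|\log|s-x||+|\log|s||+\frac{r^N}{|s|^N}\Big)\le Cr^2|\log r|\,\frac{(x/s)^N}{(s-x)^2},$$
as required for (4.7).

*The region $|s|>10r$.* By (4.4) and $\mu(\{0\})=0$, replacing $H_x$ by $H_0$ changes $e,e',e''$ by $O(m)$, $o(m/r)$, $o(m/r^2)$ respectively. These errors are admissible. After the replacement, (4.3) gives
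$$E=\sum_{n\ge N}E_n(s)z^n,\qquad|E_n(s)|\le|\epsilon(0,s)|\,2^n|s|^{-n-1}.$$
Hence $|E|\le Cr^N|s|^{-N-1}$ and $|H_0-\Pi_NH_0|\le C(r/|s|)^{N+1}$, which contribute $O(L)$ to $e'$ and $O(rL)$ to $e$. Since $\mathcal D$ annihilates the term $n=N$, we have $|\mathcal DE|\le C|\epsilon(0,s)|\,r^N|s|^{-N-2}$, whose integral is of type $\mathcal E$. This proves (4.6) and (4.7).

Along the segment, $g(z)=\langle\sigma,\sigma\rangle-a(z,\ell_x(z))$. Therefore
$$g'=b'+2\langle\sigma,e'\rangle+2\langle T',e\rangle+O(m),$$
$$g''=b''+2\langle\sigma,e''\rangle+2\langle e',e'\rangle+4\langle T',e'\rangle+2\langle T'',e\rangle+O(m).$$
When $N=0$, the terms containing $e$ itself vanish because $T$ is constant.

At the local minimum $x$ we have $g'=0$ and $g''\ge0$. Since $\sigma(x)\to\sigma_0$,
$$0\le\mathcal Dg'=\mathcal Db'-\frac{2a(0)}\pi I+\mathcal E.$$
Absorbing $\mathcal E$, and using $g'=0$ once more, we obtain
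$$I\le C\big(|\mathcal Db'(x)|+r^N\big),\qquad|b'(x)|\le C\big(L+r^2|\log r|\,I\big).\tag{4.8}$$

Suppose the analytic function $b'$ vanishes at $0$ to exact order $l$ with $0\le l<N$. The first inequality gives $I\le Cr^{l-1}$. Then (4.5) gives $L=o(r^l)$, and the second inequality gives $b'(x)=o(r^l)$, a contradiction.

So $b'=O(z^N)$, and therefore $\mathcal Db'=O(z^N)$. Now (4.8) gives $I\le Cr^N$, that is, $\int s^{-N}(s-x_i)^{-2}d\mu\le C$. Fatou's lemma yields $M_{N+2}<\infty$. ∎

Since $M_0<\infty$, all $M_N$ are finite. Write $a(z,0)=\sum a_nz^n$. Lemma 4.2 also gives
$$2\langle\sigma_0,c_n\rangle=a_n-\sum_{l=1}^{n-1}\langle c_l,c_{n-l}\rangle\qquad(n\ge1).\tag{4.9}$$

### 4.4 The moments grow at most exponentially

Constants are now independent of $n$. Since $\psi$ vanishes to infinite order at $0$, the numbers
$$A_n=(n+1)\int_{-\delta}^\delta\frac{\psi(t)}{|t|^{n+2}}\,dt$$
are finite. Let $\beta_n$ and $k^{(n)}(t)$ be the $n$-th Taylor coefficients of $B_0$ and $k_0(\cdot,t)$. By Fubini's theorem, $c_n=\beta_n-\int\psi\,k^{(n)}dt$.

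For $x=0$ and $Y=t+\mathrm i\psi(t)$ we have $D=(Y-z)(\bar Y-z)$. The $n$-th coefficient of $1/D$ is $\sum_{l=0}^nY^{-l-1}\bar Y^{\,l-n-1}$. Each summand has modulus at most $|t|^{-n-2}$, and differs from $t^{-n-2}$ by at most $(n+2)\psi(t)|t|^{-n-3}$. The $n$-th coefficient of $\log D$ is $O(|t|^{-n}|\log|t||)$. The coefficients of $S_0$ and $S_1$ grow at most geometrically, at a rate independent of $\delta$. Multiplying the series gives, for small $\delta$,
$$k^{(n)}(t)=\frac{n+1}{t^{n+2}}\Big[\frac{\sigma_0}\pi+O\Big(\epsilon_\delta+(n+2)\frac{\psi(t)}{|t|}\Big)\Big].$$
Here $\epsilon_\delta\to0$ as $\delta\to0$, and the implied constant is independent of $n$ and $\delta$.

The last error is small on average, uniformly in $n$. Indeed, integration by parts on each side of $0$ gives
$$(n+2)\int\frac{\psi^2}{|t|^{n+3}}\,dt\le2\int\frac{\psi\,|\psi'|}{|t|^{n+2}}\,dt\le2\max|\psi'|\int\frac{\psi}{|t|^{n+2}}\,dt.$$
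Thus, if $\delta$ was chosen small enough, $|c_n|\le|\beta_n|+CA_n$ for all $n$, and
$$\langle\sigma_0,\beta_n-c_n\rangle\ge\frac{a(0)}{2\pi}A_n\quad\text{for even }n.$$

Choose $\Lambda\ge1$ with $|a_n|+|\beta_n|\le\Lambda^n$ for $n\ge1$, and put $\tilde A_n=A_n+\Lambda^n$. By (4.9),
$$A_n\le C\Big(\Lambda^n+\sum_{l=1}^{n-1}\tilde A_l\tilde A_{n-l}\Big)\quad\text{for even }n\ge2.$$
For odd $n\ge3$ and $\varrho>0$, the arithmetic-geometric mean inequality gives $A_n\varrho^n\le A_{n-1}\varrho^{n-1}+A_{n+1}\varrho^{n+1}$. Hence, for even $N$, the polynomial $Z_N(\varrho)=\sum_{n=1}^N\tilde A_n\varrho^n$ satisfies
$$Z_N(\varrho)\le C_1\big(\varrho+Z_N(\varrho)^2\big),\qquad0\le\varrho\le\frac1{2\Lambda},$$
with $C_1$ independent of $N$.

Fix $0<\varrho_0<\min\{\delta,1/(2\Lambda),1/(4C_1^2)\}$. On $[0,\varrho_0]$ the function $Z_N$ cannot take the value $1/(2C_1)$, and $Z_N(0)=0$. So $Z_N(\varrho_0)<1/(2C_1)$ for all even $N$. In particular $A_n\varrho_0^n$ is bounded, which forces $\psi=0$ on $(-\varrho_0,\varrho_0)$.

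This contradicts $0\in\operatorname{supp}\mu$. Hence there are only finitely many segments.

## 5. End of the proof of Theorem A

The set $K$ is now either the whole boundary or a finite union of nondegenerate strictly convex arcs. Put $\Phi=\log\varphi'$.

**The arcs.** On the preimage of an open arc, (3.5) and Privalov's theorem give $\Phi\in C^\alpha$. If $\Phi\in C^{n,\alpha}$ locally, Schauder estimates give $\hat\sigma\in C^{n+1,\alpha}$, and then (3.5) gives $\Phi\in C^{n+1,\alpha}$. So the arc is smooth, and $U$ is smooth up to it.

For analyticity we use the hodograph method [KNS]. Take a point of the arc as origin, with inner normal $e_2$, and put $\sigma_0=\sigma(0)$. Write $U=v\sigma_0+Z$ with $\langle Z,\sigma_0\rangle=0$. Then $\nabla v(0)=e_2$ and $\nabla Z(0)=0$. Use coordinates $y=(x_1,v)$, with unknowns $h(y)=x_2$ and $Z$. With subscripts denoting $y$-derivatives,
$$\Delta v=-\frac{\mathcal Lh}{h_2},\qquad\Delta Z=\mathcal LZ-\frac{Z_2}{h_2}\mathcal Lh,\qquad\mathcal L=\partial_{11}-2\frac{h_1}{h_2}\partial_{12}+\frac{1+h_1^2}{h_2^2}\partial_{22}.$$
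So $(h,Z)$ solves an analytic system in $y_2>0$, with boundary conditions
$$Z=0,\qquad(1+h_1^2)\,h_2^{-2}\big(a(0)+\langle Z_2,Z_2\rangle\big)=a(y_1,h).$$
At the origin, the principal part of the linearization decouples into a Neumann problem for $h$ and Dirichlet problems for $Z$, all for the Laplacian. It is elliptic and satisfies the complementing condition. By Morrey's boundary analyticity theorem [Mo, Chapter 6], $h$ is analytic, and so is the arc.

**The junctions.** By a Möbius change of variable and a reflection if necessary, we may regard $\Phi$ as holomorphic in an upper half-disc. The junction corresponds to $0$, the segment to $x>0$, and the arc to $x<0$. Subtract a constant so that $\Phi(0)=0$. Then $\operatorname{Im}\Phi=0$ for $x>0$, and $\operatorname{Re}\Phi\in C^{3/4}$ for $x\le0$ by (3.5).

The imaginary part of $\Phi(z)/\sqrt z$ equals $0$ for $x>0$ and $-\operatorname{Re}\Phi(x)/\sqrt{|x|}$ for $x<0$. This is a $C^{1/4}$ function of $x$. Subtract a bounded holomorphic function with the same imaginary part on the axis near $0$. The difference extends by reflection to a punctured disc and is $O(|z|^{-1/2})$, so its singularity is removable. Thus $|\Phi(z)|\le C|z|^{1/2}$.

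The functions $\Phi(rz)/\sqrt r$ are therefore uniformly bounded on a fixed half-annulus. Their imaginary parts vanish on one straight side, and their real parts are uniformly $C^{3/4}$ on the other. Local estimates bound them in $C^{3/4}$ on a smaller half-annulus. Scaling back gives $\Phi\in C^{1/2}$ near $0$.

Hence $\varphi\in C^{1,1/2}(\overline{\mathbb D})$ with $\varphi'\ne0$, and Theorem A follows. ∎

## 6. Proof of Theorem C

We show that an arbitrarily small smooth change of $a$ can create an almost-corner inside a segment, and then iterate.

### 6.1 A family of uniquely solvable problems

For convex $\Omega\ni0$ with conformal radius $R(\Omega)$, put
$$E_a(\Omega)=\int_\Omega a-2\pi\log R(\Omega).$$
Fix a smooth convex $\Omega_0\ni0$ whose boundary contains a segment. Let $G_0(\theta)$ be the value of $|\varphi_0'|^{-2}$ at its boundary point with polar angle $\theta$. Put
$$a_0=\min G_0+\chi_0(r)(G_0(\theta)-\min G_0),$$
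where $\chi_0$ is smooth and nondecreasing, vanishes near $0$, and equals $1$ for $r\ge\frac12\operatorname{dist}(0,\partial\Omega_0)$.

Call a smooth weight $a$ *admissible* if $a-a_0$ is supported in a fixed large disc and $\|a-a_0\|_{C^1}<\varepsilon_0$. For small $\varepsilon_0$, such weights satisfy $a\ge c$ and $\partial_r(r^2a)\ge cr$. By Koebe's theorem and Blaschke selection, $E_a$ has global minimizers. They all lie in the class $\mathcal C$ of convex sets between two fixed discs centred at $0$.

Take a smooth radial $f\ge0$ supported in a small disc $B_\varepsilon$, with $\int f=2\pi$. If $\Omega\supset B_\varepsilon$, the mean value property gives $\int fu=C_f+2\pi\log R(\Omega)$, with $C_f$ independent of $\Omega$. Otherwise $\Omega$ lies in a half-plane that contains $B_\varepsilon$ and is tangent to it, so $\int fu\le C_f+2\pi\log(2\varepsilon)$. For small $\varepsilon$, the global minimizers of $E_a$ are therefore exactly those of (P) with $j=a-fu$. Section 3 applies to them, with
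$$g=G-a,\qquad G\circ\varphi=e^{-2W}.$$

Marcus's radial averaging theorem [Ma] says that $\log R$ is a concave functional of the logarithm of the radial function of a star-shaped domain. The functional $\int_\Omega a$ is uniformly convex in that variable on $\mathcal C$. So for $\Omega,\Omega_1\in\mathcal C$ and $y=\log(\gamma/\gamma_1)$,
$$E_a(\Omega_1)-E_a(\Omega)\ge-\int g\gamma^{-2}y\,d\theta+c\int y^2d\theta.\tag{6.1}$$
For $(\Omega_0,a_0)$ we have $g=0$, so $\Omega_0$ is the unique minimizer of $E_{a_0}$.

As $(\Omega,a)\to(\Omega_0,a_0)$, we have $\varphi\to\varphi_0$ uniformly and $\kappa\to\kappa_0$ weakly. Lower semicontinuity in (3.4) then gives $\sup g_+\to0$. If $\Omega$ satisfies (3.1), then $\int g\gamma^{-2}(e^{-y}-1)\ge0$, and so
$$-\int g\gamma^{-2}y\ge-\int g\gamma^{-2}(e^{-y}-1+y)\ge-C\sup g_+\int y^2.$$
Combining this with (6.1) and decreasing $\varepsilon_0$, we obtain a neighbourhood $\mathcal N$ of $\Omega_0$ with the following property.

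**(U)** For admissible $a$, the functional $E_a$ has a unique global minimizer $\Omega_a$. It depends continuously on $a$, and it is the only set in $\mathcal N$ satisfying (3.1).

The multiplier $\xi_a$ is also continuous in $a$, in the uniform norm. Indeed, the potentials $W_a$ equal $-\frac12\log a\circ\varphi_a$ on $\operatorname{supp}\kappa_a$, so they are uniformly bounded by the maximum principle. By (3.4) they vary continuously in $L^1(\partial\mathbb D)$. Hence $g\gamma^{-3}$ varies continuously in the weak-$*$ topology of $L^\infty$. Finally, $\xi$ is determined by its zero Cauchy data at one point of $K$, and each point of $K$ is a limit of such points for the approximating sets.

We will change weights by the following rule, which follows from (3.3) and (U).

**(M)** Let $(s,h)$ be Cartesian coordinates along and across a segment of $\partial\Omega_a$. Let $\beta(s)$ be smooth and compactly supported in the segment, and let $\chi(h)$ be a narrow cutoff equal to $1$ near $0$. Suppose $a-\beta''\chi$ is admissible. Then it has the same minimizer as $a$ if and only if $\zeta+\beta\ge0$. In that case $\zeta$ is replaced by $\zeta+\beta$.

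### 6.2 Creating an almost-corner

Call an admissible weight *degenerate* if $\zeta$ vanishes on an interval of some segment. The weight $a_0$ is degenerate. Put
$$N_\omega(a)=\sup_{X\ne Y\in\partial\Omega_a}\frac{|\nu(X)-\nu(Y)|}{\omega(|X-Y|)}.$$
This is lower semicontinuous in $a$, because normals converge when convex sets converge to a $C^1$ convex set.

**Lemma 6.1.** *For every degenerate $a$, every $n\ge1$ and every $\eta>0$, there is a degenerate $\tilde a$ with $\|\tilde a-a\|_{C^n}<\eta$ and $N_\omega(\tilde a)>n$.*

*Proof.* Let $\Omega=\Omega_a$, and suppose $\zeta=0$ for $|s|\le2l$. Let $P$ be the point $s=0$, put $z_P=\varphi^{-1}(P)$, and let $\Sigma$ be the closed angular sector subtended by $|s|\le l$.

Choose $\beta_1\ge0$ supported in $(-2l,2l)$ and positive for $0<|s|\le l$, with $\beta_1(0)=0<\beta_1''(0)$ and $\|\beta_1\|_{C^{n+2}}$ small. By (M), $a_*=a-\beta_1''\chi$ has minimizer $\Omega$, and
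$$c_*:=\tfrac12\log\frac{G(P)}{a_*(P)}>0.$$
Choose $\beta_2$ supported in $(-l/2,l/2)$ with $\beta_2(0)<0$, and put $a_\tau=a_*-\tau\beta_2''\chi$. A subscript $\tau$ refers to this weight and its minimizer. By (M), $\Omega_\tau\ne\Omega$ for small $\tau>0$, while $\Omega_\tau\to\Omega$ as $\tau\to0$.

*Step 1: $K_\tau\cap\Sigma$ is nonempty and shrinks to $P$.* If it were empty, $\partial\Omega_\tau\cap\Sigma$ would be the graph of a small affine function of $s$. Since $\beta_2''$ is orthogonal to affine functions, $\beta_2''\chi$ would have the same integral over $\Omega_\tau$ and $\Omega$. Then $\Omega_\tau$ would minimize $E_{a_*}$, contradicting uniqueness. The set shrinks to $P$ because the uniform limit of $\xi_\tau$ is positive on the rest of $\partial\Omega\cap\Sigma$.

*Step 2: $K_\tau\cap\Sigma$ is connected for small $\tau$.* Otherwise, along a sequence, some segment of $\partial\Omega_\tau$ shrinks to $P$. On it, $g_\tau$ vanishes at the ends and has mean zero. Hence $-2W_\tau-\log a_\tau\circ\varphi_\tau$ has a nonpositive interior minimum at a point $z_\tau\to z_P$ of its preimage.

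Differentiate along the circle. There $\varphi_\tau$ traces a straight line with bounded speed $e^{W_\tau}$. The first-order condition bounds $W_\tau'(z_\tau)$, and the second-order condition then gives
$$W_\tau''(z_\tau)=\frac1\pi\int\frac{d\kappa_\tau(z')}{|z_\tau-z'|^2}\le C.$$
The logarithms in (3.4) are therefore uniformly integrable, so $W_\tau(z_\tau)\to W(z_P)$. The minimum values then tend to $2c_*>0$, a contradiction.

*Step 3: the normal turns quickly.* The preimage of $K_\tau\cap\Sigma$ is thus a nondegenerate arc $I_\tau$ shrinking to $z_P$. On it,
$$W_\tau=-\tfrac12\log a_\tau\circ\varphi_\tau\to W(z_P)+c_*.$$
The part of $\kappa_\tau$ outside $I_\tau$ stays away from $z_P$ and converges weakly to $\kappa$. So for small $\tau$,
$$\int_{I_\tau}\log\frac1{|z-z'|}\,d\kappa_\tau(z')\ge c_*\quad\text{for all }z\in I_\tau.$$
Integrate against the equilibrium measure of $I_\tau$, whose capacity is comparable to $|I_\tau|$. This gives
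$$\kappa_\tau(I_\tau)\ge\frac{c_*}{\log(C/|I_\tau|)}.$$
The normal turns by the angle $\kappa_\tau(I_\tau)\to0$ along a boundary arc of length at most $C|I_\tau|$. Since $\omega(r)|\log r|\to0$, we get $N_\omega(a_\tau)\to\infty$.

*Step 4: restoring degeneracy.* For small $\tau$, the part of $\partial\Omega_\tau$ over $l/4\le s\le l$ is straight. By Schwarz reflection, $g_\tau\to\beta_1''$, and hence $\zeta_\tau\to\beta_1$, in $C^\infty$ on $[l/2,3l/4]$. Apply (M) to $\Omega_\tau$ with $\beta=-\chi_1\zeta_\tau$, where $0\le\chi_1\le1$ is a fixed cutoff supported in that interval and equal to $1$ on a subinterval.

The resulting weight $\tilde a$ is degenerate and has minimizer $\Omega_\tau$. Moreover
$$\|\tilde a-a\|_{C^n}\le C\|\beta_1\|_{C^{n+2}}+o(1)\quad\text{as }\tau\to0.$$
Choose first $\beta_1$ and then $\tau$ small. ∎

Starting from $a_0$, Lemma 6.1 gives degenerate weights $a_n$ with $N_\omega(a_n)>n$ and $\|a_n-a_{n-1}\|_{C^n}<2^{-n}$. By lower semicontinuity, there is a closed $C^1$ ball about each $a_n$, within the admissible range, on which $N_\omega>n$. Choose the increments so small that all later weights stay in the interior of that ball. The limit $a$ is then smooth and admissible, and $N_\omega(a)=\infty$. This proves Theorem C. ∎
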